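\documentclass{llncs}
\usepackage[ruled,linesnumbered]{algorithm2e}
\usepackage{amssymb,amsmath}
\usepackage{tikz}

\newcommand{\vol}{\operatorname{vol}}
\newcommand{\order}{\ensuremath{\mathtt{order}}}
\newtheorem{fact}{Fact}

\begin{document}

\title{Near-Linear Time Algorithm for Minimal Elimination Orderings
  and Minimal Triangulations of Undirected Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
  A minimal triangulation makes a graph chordal by adding an
  inclusion-minimal set of edges, and a minimal elimination ordering
  describes one in linear space. Since 1976 the best bound for
  finding such an ordering in a general sparse graph $G=(V,E)$ has
  been $O(|V|\cdot|E|)$, and the improvements for dense graphs rely on
  fast matrix multiplication. We give a deterministic combinatorial
  algorithm that takes $O(|V|+|E|\log^2|V|)$ time on every graph. The
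  triangulation itself is obtained in constant extra time per added
  edge. As a consequence, a connected graph with clique number $q$ can
  be decomposed by clique separators in $O(q\,|E|\log^2|V|)$ time.
\end{abstract}

\section{Introduction}
\label{sec:intro}

A graph is \emph{chordal} if it has no \emph{hole}, that is, no
chordless cycle on four or more vertices. A \emph{triangulation} of a
graph $G$ is a chordal supergraph $F$ on the same vertices, and the
added edges are its \emph{fill}. It is \emph{minimal} if no proper
subgraph of $F$ is a triangulation of $G$. Minimal triangulations
arose in sparse Gaussian elimination and are a basic tool for
treewidth and graph decomposition; see the survey~\cite{Heggernes06}.
Finding a fill of minimum size is NP-hard~\cite{Yannakakis81}.

We study how fast a minimal triangulation of a connected graph with
$n$ vertices and $m$ edges can be found. The fill may have
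$\Theta(n^2)$ edges even when $m=O(n)$, so the customary output is a
\emph{minimal elimination ordering}, a vertex ordering that determines
the triangulation. To our knowledge, two questions have remained open:
whether subquadratic time is possible on all sparse graphs, and
whether matrix multiplication is needed to get well below cubic time
on dense ones.

We settle both by computing a minimal elimination ordering in
$O(m\log^2 n)$ deterministic time. This gives a minimal triangulation
in $O(m\log^2 n+f)$ time, where $f$ is the size of its fill. Both
bounds are optimal up to the factor $\log^2 n$, which we do not know
how to remove. We also decompose a graph with clique number $q$ by
clique separators in $O(qm\log^2 n)\subseteq O(m^{3/2}\log^2 n)$ time.
Our main tool is the \emph{cleanup} operation that Ferreira, Grossi,
Rizzi, Sacomoto and Sagot~\cite{FGRSS14} designed for listing
chordless cycles.

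The $O(nm)$ bound is due to Rose, Tarjan and Lueker~\cite{RTL76} and
to Ohtsuki~\cite{Ohtsuki76}, and several later algorithms match
it~\cite{BBHP04,BBHSV06}. Using matrix multiplication, Kratsch and
Spinrad~\cite{KS06} obtained $O(n^{2.69})$ time, and Heggernes, Telle
and Villanger~\cite{HTV05} obtained $O(n^\omega\log n)$, where
$O(n^\omega)$ is the cost of one matrix product.
Dahlhaus~\cite{Dahlhaus98,Dahlhaus02} reached linear or almost linear
time for planar graphs and graphs of bounded degree. For decomposition
by clique separators, Tarjan~\cite{Tarjan85} gave an $O(nm)$
algorithm, and Coudert and Ducoffe~\cite{CD18} showed that
$O(\min\{n^\omega,q^2n\})$ time suffices beyond that of computing a
minimal triangulation.

\section{Preliminaries}
\label{sec:prelim}

The input $G=(V,E)$ is a simple undirected graph with $n\geq 2$.
Components can be treated separately, so we take $G$ to be connected.
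For a graph $H$ and a vertex set $W$, we write $H[W]$ for the induced
subgraph, $H\setminus W$ for the graph left after deleting $W$, and
$H+W$ for the graph obtained by turning $W$ into a clique. The set
$N_H(W)$ consists of the vertices outside $W$ with a neighbour in $W$.
Without a subscript, $N$ always refers to the input graph $G$. The
\emph{volume} of $W\subseteq V$ is $\vol(W)=\sum_{v\in W}(1+|N(v)|)$,
so $\vol(V)=n+2m=O(m)$.

A vertex ordering is \emph{perfect} for a graph if the later
neighbours of every vertex form a clique. A graph with a perfect
ordering is chordal, as the first vertex of a hole would violate this
condition. Given an ordering $\alpha$ of $V$, the graph $G_\alpha$ is
obtained from $G$ by visiting the vertices in order and turning the
current later neighbours of each into a clique. It can be built from
$G$ and $\alpha$ in time linear in its size~\cite{RTL76,TY84}. We call
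$\alpha$ a \emph{minimal elimination ordering} if $G_\alpha$ is a
minimal triangulation of $G$. The ordering $\alpha$ is perfect for
$G_\alpha$ and, by induction along $\alpha$, every supergraph of $G$
for which $\alpha$ is perfect contains $G_\alpha$. Hence:

\begin{fact}
  \label{fact:perfect}
  If $\alpha$ is perfect for a minimal triangulation $F$ of $G$, then
  $G_\alpha=F$, and so $\alpha$ is a minimal elimination ordering.
\end{fact}

We shall delete vertices from $G$ while keeping a spanning forest of
what is left. Every vertex carries two independent flags, \emph{red}
and \emph{blue}, and we use three \emph{forest operations}:
\begin{enumerate}
\item set or clear a flag;
\item given a vertex, return an identifier of its tree, the volume of
  that tree, and a blue vertex of that tree if there is one;
\item given $w$ and $v$ in the same tree, return the red vertex
  closest to $w$ on the tree path from $w$ to $v$.
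\end{enumerate}
Holm, de Lichtenberg and Thorup~\cite{HLT01} maintain a spanning
forest deterministically in $O(\log^2 n)$ amortized time per edge
insertion or deletion, and each update changes at most two forest
edges. If the forest is mirrored in Euler tour trees~\cite{HK99} and
in link-cut trees~\cite{ST83}, each forest operation takes
$O(\log n)$ amortized time.

A standard way to build a minimal triangulation is to turn a minimal
separator into a clique and recurse on the resulting
pieces~\cite{KKS97,PS97}. One such separator is the neighbourhood of a
component left after deleting a vertex together with its neighbours.
This observation underlies the triangulation algorithm
of~\cite{BBHSV06} and the separator listing algorithms
of~\cite{KK98,BBC00}. There are two costs. Finding a separator takes a
graph search, and the cliques created so far overlap, which makes it
hard to tell which pairs are still non-adjacent. Matrix multiplication
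is used in~\cite{HTV05} to handle many such cliques at once.

\section{Our Approach and Key Ideas}
\label{sec:approach}

We remove the second cost by choosing the separators so that every
subproblem sees only \emph{two} added cliques. We remove the first by
an idea of~\cite{FGRSS14}: an arbitrary path, read off a dynamic
spanning forest, is enough to expose a useful neighbour of the current
vertex, and only the neighbours exposed in this way need to be
deleted.

\subsection{Certificates for fill edges}

Two vertices must be adjacent in a chordal graph if they have a common
neighbour $x$ and are joined by a path whose interior avoids $x$ and
its neighbours. Any such path will do, because it contains a chordless
one. This yields the following special case of the separator rule
of~\cite{KKS97}, which we prove for completeness.

\begin{lemma}
  \label{lem:glue}
  Let $H[B]$ be non-empty and connected, let $T=N_H(B)$, and let
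  $x\notin B\cup T$ be adjacent in $H$ to all of $T$. If $F_1$ and
  $F_2$ are minimal triangulations of $H[B\cup T]+T$ and
  $(H\setminus B)+T$ respectively, then $F=F_1\cup F_2$ is a minimal
  triangulation of $H$.
\end{lemma}
\begin{proof}
  We have $H\subseteq F$, $F[B\cup T]=F_1$ and $F\setminus B=F_2$. A
  hole of $F$ with a vertex in $B$ and a vertex outside $B\cup T$
  would contain two non-consecutive vertices of the clique $T$. So
  every hole lies in $F_1$ or $F_2$, and $F$ is chordal.

  Let $F'$ be chordal with $H\subseteq F'\subseteq F$, and suppose
  that $u,v\in T$ are distinct and non-adjacent in $F'$. There is a
  $uv$-path in $F'$ with interior in $B$, and a shortest one is
  chordless. Since $x$ has no neighbour in $B$ even in $F$, this path
  forms a hole with $x$, a contradiction. Thus $T$ is a clique of
  $F'$. Then $F'[B\cup T]$ and $F'\setminus B$ are triangulations of
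  the two graphs in the statement. By minimality they equal $F_1$ and
  $F_2$, so $F'=F$. \qed
\end{proof}

\subsection{From triangulations to two-clique instances}
\label{sub:instances}

An \emph{instance} is a tuple $I=(U,Y,X,Z)$ of subsets of $V$, where
$U$, $X$, $Z$ are pairwise disjoint, $\emptyset\neq Y\subseteq U$, and
\begin{description}
\item[(I1)] every component of $G[U]$ meets $Y$;
\item[(I2)] every vertex of $X$ has a neighbour in $U$ in the graph $G$.
\end{description}
The instance \emph{owns} the vertices of $U$. Those in $Y$ are its
\emph{targets} and those in $U\setminus Y$ are \emph{free}. It stands
for the graph
\[
  H_I=\bigl(G[U\cup X\cup Z]+(X\cup Z)\bigr)+(Y\cup Z).
\]
An ordering of $U$ \emph{solves} $I$ if, when followed by the clique
$X\cup Z$ in any order, it is perfect for some minimal triangulation
of $H_I$. For any vertex $b$, the instance
$(V,\{b\},\emptyset,\emptyset)$ stands for $G$ itself. We reduce an
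instance to its \emph{children} by one of two rules.

\paragraph{Closing.}
If $X=\emptyset$, then for each component $D$ of $G[U\setminus Y]$ we
pick any $b\in D$ and form the child
\begin{equation}
  \label{eq:close}
  I_D=\bigl(D,\ \{b\},\ N(D)\cap(Y\cup Z),\ \emptyset\bigr).
\end{equation}
It satisfies (I1) and (I2). As $Y\cup Z$ is a clique of $H_I$, the
child stands for the induced subgraph $H_I[D\cup N_{H_I}(D)]$.

\paragraph{Pivoting.}
If $X\neq\emptyset$, we pick any \emph{pivot} $x\in X$. Let $B$ be the
union of the components of $G[U\setminus N(x)]$ that meet $Y$, and put
\[
  Q=N(B)\cap(U\setminus Y),\qquad X_B=N(B)\cap X .
\]
By the definition of $B$,
\begin{equation}
  \label{eq:basic}
  Q\subseteq N(x),\qquad Y\setminus B=Y\cap N(x),\qquad x\notin X_B .
\end{equation}
Borrowing the term from~\cite{FGRSS14}, we call the vertices of $Q$
the \emph{good} neighbours of $x$. The children are
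\begin{align}
  I_1&=\bigl(B,\ \ Y\cap B,\ \ X_B\cup Q,\ \ Z\cup(Y\setminus B)\bigr),
  \label{eq:first}\\
  I_2&=\bigl(U\setminus B,\ \ (Y\setminus B)\cup Q,\ \
       X\setminus(X_B\cup\{x\}),\ \ Z\cup X_B\cup\{x\}\bigr),
  \label{eq:second}
\end{align}
where $I_1$ is omitted when $B=\emptyset$. The next lemma shows that,
on each side, the new clique absorbs what remains of one old clique.

\begin{lemma}
  \label{lem:pivot}
  The children produced by pivoting are instances. Let $H=H_I$. If
  $B=\emptyset$, then $H_{I_2}=H$. Otherwise $H$, $B$, $T=N_H(B)$ and
  $x$ satisfy the hypotheses of Lemma~\ref{lem:glue}, and
  $H_{I_1}=H[B\cup T]+T$ and $H_{I_2}=(H\setminus B)+T$.
\end{lemma}
\begin{proof}
  Disjointness is immediate, and $I_1$ satisfies (I1) and (I2) by the
  definitions of $B$, $Q$ and $X_B$. Consider $I_2$. The set
  $U\setminus B$ contains $N(x)\cap U$, which is non-empty by (I2). A
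  component of $G[U\setminus B]$ either is a component of $G[U]$, and
  then meets $Y\setminus B$, or has a vertex in $N(B)$, which lies in
  $(Y\setminus B)\cup Q$. This gives (I1) and shows that $I_2$ has a
  target. A vertex of $X\setminus X_B$ has a neighbour in $U$ and none
  in $B$, which gives (I2).

  If $B=\emptyset$, then $Q=X_B=\emptyset$ and $Y\subseteq N(x)$. So
  $Y\cup Z\cup\{x\}$ is already a clique of $H$, and $H_{I_2}=H$.

  Let $B\neq\emptyset$. Every component of $G[B]$ meets the clique $Y$
  of $H$, so $H[B]$ is connected. The edges of $H$ at $B$ are edges of
  $G$ or edges of the clique $Y\cup Z$, whence
  \[
    T=X_B\cup Q\cup Z\cup(Y\setminus B).
  \]
  By~\eqref{eq:basic}, and because $X\cup Z$ is a clique, $x$ lies
  outside $B\cup T$ and is adjacent in $H$ to all of $T$.

  The graph $H_{I_1}$ has vertex set $B\cup T$ and added cliques $T$
  and $Y\cup Z$. The part of $X\cup Z$ inside $B\cup T$ is contained
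  in $T$. Hence $H_{I_1}=H[B\cup T]+T$. The graph $H_{I_2}$ has the
  vertices of $H\setminus B$ and added cliques $X\cup Z$ and
  $T\cup\{x\}$. The part of $Y\cup Z$ outside $B$ is contained in $T$,
  and the edges from $x$ to $T$ are in $H$. Hence
  $H_{I_2}=(H\setminus B)+T$. \qed
\end{proof}

\subsection{Difficulty of splitting an instance}

The obvious way to find $B$ is a search from $Y\setminus N(x)$. This
is quadratic already on a cycle, where $B$ may contain all but one or
two vertices of $U$ for $\Theta(n)$ pivots in a row.

Working from the side of the pivot can be just as slow. Join a vertex
$x$ to every vertex of a path $w_1\dots w_r$ and attach a leaf $b_i$
to each $w_i$. If the targets picked are $x,b_1,b_2,\dots$, then $x$
can be the pivot $r$ times. Each time only $B=\{b_i\}$ is split off,
while $x$ has $\Theta(r)$ neighbours in $U$ on average.

We will therefore work from both sides in lockstep and stop as soon as
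one side is known, a device used by Even and Shiloach~\cite{ES81}.
This requires a way to list $U\setminus B$ in time proportional to its
own volume. The obstacle is that we must recognize which vertices are
still connected to a target without walking through $B$.

\subsection{Single deletion property}

Call an instance \emph{pending} if it has been created but not yet
replaced by its children. Pending instances own disjoint sets. The
\emph{free graph} is the subgraph of $G$ induced by the free vertices
of all pending instances.

\begin{lemma}
  \label{lem:free}
  The free graph changes only by vertex deletions: a pivoting deletes
  $Q$, and a closing deletes the chosen vertices $b$. No edge joins
  free vertices of distinct pending instances.
\end{lemma}
\begin{proof}
  After a pivoting, every old target is a target of the child that
  owns it, and the new targets are the vertices of $Q$. After a
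  closing, no child owns an old target, and the new targets are the
  vertices $b$. This proves the first claim.

  The second follows by induction. The children of a closing own
  distinct components of $G[U\setminus Y]$. In a pivoting, every
  vertex of $U\setminus B$ adjacent to $B$ is a target of $I_2$. \qed
\end{proof}

So a single spanning forest of the free graph serves all instances.
If we can find $Q$ while deleting no other vertex, then no deletion is
ever undone, and each edge of $G$ is deleted once in the whole run.

\subsection{Cleanup of the pivot}
\label{sub:cleanup}

The cleanup of~\cite{FGRSS14} has exactly this feature. We adapt it to
a set of targets, and we query the forest paths instead of traversing
them. Let $R=U\setminus Y$. Make a vertex of $R$ red if it is adjacent
to $x$, and blue if it has a neighbour in $Y\setminus N(x)$. Then, for
each red vertex $v$ in turn, do the following.
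\begin{quote}
  While $v$ has not been deleted and its tree contains a blue vertex
  $w$, delete from the free graph the red vertex closest to $w$ on the
  tree path from $w$ to $v$.
\end{quote}
By Lemma~\ref{lem:free}, all trees involved lie inside $R$.

\begin{lemma}
  \label{lem:cleanup}
  Every vertex deleted by the cleanup is in $Q$. At the end all of $Q$
  has been deleted, and a vertex of $R\setminus Q$ is in $B$ if and
  only if its tree contains a blue vertex. The loop makes
  $O(|N(x)\cap U|)$ forest operations.
\end{lemma}
\begin{proof}
  Let $u\in R$. Then $u\in B$ if and only if some path in $G[U]$ leads
  from $Y$ to $u$ and avoids $N(x)$. Similarly, $u\in Q$ if and only
  if some such path meets $N(x)$ exactly in $u$. Keeping only the part
  of the path after its last vertex in $Y$, we obtain:
  \begin{enumerate}
  \item[(a)] $u\in B$ if and only if $G[R]$ has a path from a blue
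    vertex to $u$ with no red vertex;
  \item[(b)] $u\in Q$ if and only if $G[R]$ has a path from a blue
    vertex to $u$ whose only red vertex is $u$.
  \end{enumerate}
  The tree path from $w$ to the vertex being deleted is as in (b), so
  that vertex is in $Q$.

  Components only shrink, so at the end no tree contains both a red
  and a blue vertex. Only red vertices are deleted. If some $u\in Q$
  survived, its path from (b) would survive too and put $u$ in a tree
  with a blue vertex, a contradiction. Likewise the paths from (a)
  survive, so each vertex of $B\cap R$ is in a tree with a blue
  vertex. Conversely, such a tree has no red vertex, and so lies in
  $B$ by (a).

  Each test of the loop condition either leads to the deletion of a
  red vertex or ends the turn of one. This bounds the number of
  operations. \qed
\end{proof}

\section{Ordering Algorithm}
\label{sec:algorithm}

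Algorithm~\ref{alg:order} applies the two rules of
Section~\ref{sub:instances} recursively and outputs the vertices of
$U$ one at a time. The first call is
$\order(V,\{b\},\emptyset,\emptyset)$ for an arbitrary vertex $b$. No
fill edge is ever created explicitly.

\begin{algorithm}
\caption{$\order(U,Y,X,Z)$}\label{alg:order}
\eIf{$X=\emptyset$}{
  form $I_D$ by~\eqref{eq:close} for every component $D$ of
    $G[U\setminus Y]$\;
  \ForEach{such component $D$}{$\order(I_D)$\;}
  output the vertices of $Y$ in any order\;
}{
  $x:=$ any vertex of $X$\;
  \eIf{$Y\subseteq N(x)$}{
    $\order(U,Y,X\setminus\{x\},Z\cup\{x\})$\;
  }{
    run a search for $B$ and the cleanup of $x$ in lockstep, until
      $B$ or $U\setminus B$ is listed\;
    form $I_1$ and $I_2$ by~\eqref{eq:first} and~\eqref{eq:second}\;
    $\order(I_1)$\;
    $\order(I_2)$\;
  }
}
\end{algorithm}

\begin{figure}
\centering
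\begin{tikzpicture}[vertex/.style={circle,draw,fill=black,inner sep=1.8pt}]
  \node[vertex,label=left:$v_0$]  (a0) at (0,0) {};
  \node[vertex,label=above:$v_1$] (a1) at (0.8,0.8) {};
  \node[vertex,label=above:$v_2$] (a2) at (2,0.8) {};
  \node[vertex,label=right:$v_3$] (a3) at (2.8,0) {};
  \node[vertex,label=below:$v_4$] (a4) at (2,-0.8) {};
  \node[vertex,label=below:$v_5$] (a5) at (0.8,-0.8) {};
  \draw (a0)--(a1)--(a2)--(a3)--(a4)--(a5)--(a0);
  \node[vertex,label=left:$v_0$]  (b0) at (5.5,0) {};
  \node[vertex,label=right:$v_2$] (b2) at (8.5,0) {};
  \node[vertex,label=above:$v_1$] (b1) at (7,0.8) {};
  \node[vertex,label=above:$v_3$] (b3) at (7,0) {};
  \node[vertex,label=below:$v_4$] (b4) at (7,-0.8) {};
  \foreach \u in {b1,b3,b4} \draw (b0)--(\u)--(b2);
\end{tikzpicture}
\caption{The graphs of the worked example (left) and of
  Remark~\ref{rem:retire} (right).}
\label{fig:example}
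\end{figure}

As an illustration, take the cycle in Fig.~\ref{fig:example} with
first target $v_0$. Closing with $b=v_2$ gives
$(\{v_1,\dots,v_5\},\{v_2\},\{v_0\},\emptyset)$. The pivot $v_0$ has
$B=\{v_2,v_3,v_4\}$ and good neighbours $v_1,v_5$. In the first child,
the pivot $v_1$ is adjacent to the only target and simply moves to
$Z$. The pivot $v_5$ then splits off $v_4$, and the pivot $v_4$ splits
off $v_3$. The output is $v_2v_3v_4v_1v_5v_0$, whose fill
$\{v_1v_3,v_1v_4,v_1v_5\}$ is minimal.

\begin{remark}
  \label{rem:retire}
  The vertices of $X_B$ must move to $Z$ in $I_2$, although they have
  not served as pivots. On the right of Fig.~\ref{fig:example},
  picking the targets $v_0,v_1,v_3$ leads to
  $(\{v_2,v_3,v_4\},\{v_3\},\{v_0,v_1\},\emptyset)$. The pivot $v_1$
  gives $B=\{v_3\}$, $Q=\{v_2\}$ and $X_B=\{v_0\}$. The output is
  $v_3v_4v_2v_1v_0$, with the single fill edge $v_0v_2$. If $v_0$ were
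  still available as a pivot in $I_2$, it would place $v_2$ before
  $v_4$ and cause the superfluous fill edge $v_1v_4$.
\end{remark}

\begin{lemma}
  \label{lem:solves}
  On every instance $I$, Algorithm~\ref{alg:order} terminates and its
  output solves $I$.
\end{lemma}
\begin{proof}
  We use induction on $(|U|,|X|)$ in lexicographic order. This pair
  decreases from an instance to each of its children. Let $H=H_I$.

  Suppose that $X=\emptyset$. For each component $D$, let $F_D$ be the
  minimal triangulation of $H[D\cup N_H(D)]$ given by induction. Let
  $F$ be the union of the graphs $F_D$ and the clique $Y\cup Z$.
  Consider the output followed by $Z$. A vertex of $D$ has the same
  later neighbours in $F$ as in $F_D$, and a vertex of $Y\cup Z$ has
  all its later neighbours in $Y\cup Z$. So this ordering is perfect
  for $F$, and $F$ is a triangulation of $H$. A chordal graph between
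  $H$ and $F$ induces $F_D$ on $D\cup N_H(D)$, by the minimality of
  $F_D$, and contains the clique $Y\cup Z$. Hence it equals $F$.

  Suppose that $X\neq\emptyset$. The condition $Y\subseteq N(x)$ is
  equivalent to $B=\emptyset$. In that case the only child has the
  same graph and the same set $U$ by Lemma~\ref{lem:pivot}, and we are
  done. Otherwise, let $F_1$ and $F_2$ be the minimal triangulations
  given by induction for $I_1$ and $I_2$. By Lemmas~\ref{lem:glue}
  and~\ref{lem:pivot}, $F=F_1\cup F_2$ is a minimal triangulation of
  $H$. Since $B$ is output first, a vertex of $B$ has the same later
  neighbours in $F$ as in $F_1$, and any other vertex has the same
  later neighbours in $F$ as in $F_2$. So the output followed by
  $X\cup Z$ is perfect for $F$. \qed
\end{proof}

Applying the lemma to the first call and using
Fact~\ref{fact:perfect}, we obtain correctness.

\begin{theorem}
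  \label{thm:correct}
  Algorithm~\ref{alg:order} outputs a minimal elimination ordering of
  $G$.
\end{theorem}

\begin{theorem}
  \label{thm:time}
  Algorithm~\ref{alg:order} can be implemented in
  $O(m\,t_u+m\,t_q\log n)$ time. Here $t_u$ is the amortized cost of
  updating the spanning forest for one edge insertion or deletion, and
  $t_q$ bounds the amortized cost of a forest operation or of an
  operation on a balanced search tree with at most $n$ keys.
\end{theorem}

Section~\ref{sec:analysis} is devoted to the proof. The data
structures of Section~\ref{sec:prelim} give $t_u=O(\log^2 n)$ and
$t_q=O(\log n)$, and our main result follows.

\begin{corollary}
  \label{cor:main}
  A minimal elimination ordering of $G$ can be computed
  deterministically in $O(m\log^2 n)$ time, and a minimal
  triangulation in $O(m\log^2 n+f)$ time, where $f$ is the size of its
  fill.
\end{corollary}

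The ordering can also be used without ever building the fill.

\begin{corollary}
  \label{cor:clique}
  If $G$ has clique number $q$, it can be decomposed along clique
  separators into pieces that have no clique separator in
  $O(qm\log^2 n)$ time. The value of $q$ need not be known.
\end{corollary}
\begin{proof}
  Name the vertices $1,\dots,n$ along a minimal elimination ordering
  $\alpha$. Let $D_v$ be the component of $v$ in $G[\{1,\dots,v\}]$.
  Then $S_v=N(D_v)$ is the set of later neighbours of $v$ in
  $G_\alpha$~\cite{RTL76}. Tarjan~\cite{Tarjan85} proves that the
  following procedure gives the required decomposition. For
  $v=1,\dots,n$, let $A$ be the component of $v$ in the current graph
  minus $S_v$. If $S_v$ is a clique of $G$ and some current vertex
  lies outside $A\cup S_v$, output the piece $A\cup S_v$ and delete
  $A$. What remains at the end is the last piece.

  Earlier pieces were attached along cliques, so their removal keeps
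  the rest of $D_v$ connected, and $A$ is exactly this rest. The sets
  $D_v$ form a tree under inclusion, in which the children of $D_v$
  are the components of $G[D_v\setminus\{v\}]$. Union-find builds this
  tree in $O(m\log n)$ time. Given the sets $S_v$ that are cliques,
  the tree yields all pieces in $O(qn)$ time, the second condition
  being checked by counting.

  It remains to test each $S_v$. It consists of the later
  $G$-neighbours of $v$ and the sets $S_c\setminus\{v\}$ of the
  children. We take over the search tree of the child with largest
  $\vol(D_c)$, if there is a child, delete $v$, and insert the other
  elements. As $|S_c|\leq\vol(D_c)$, and every other child has at most
  half the volume of $D_v$, there are $O(m\log n)$ insertions in
  total. The stored set is divided into a clique and a waiting part,
  which receives the new elements. At $v$ we test waiting vertices
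  against the clique one at a time, move each into it on success, and
  stop at the first failure. Then $S_v$ is a clique if and only if no
  failure occurs. There is at most one success per insertion and one
  failure per vertex $v$. Each costs at most $q$ adjacency tests of
  $O(\log n)$ time. \qed
\end{proof}

\section{Amortized Analysis}
\label{sec:analysis}

The recursion tree has three kinds of nodes: \emph{closing} nodes
($X=\emptyset$), \emph{unary} nodes (pivotings with $B=\emptyset$),
and \emph{branching} nodes (pivotings with $B\neq\emptyset$). For a
unary or branching node $r$, let $e(r)=|Y\cap N(x)|$. At every node
with children, call \emph{heavy} one child that owns the largest
volume, and call the others \emph{light}. Let $\lambda(r)$ be the
total volume owned by the light children of $r$. For a branching node,
$\lambda(r)=\min\{\vol(B),\vol(U\setminus B)\}$.

\begin{lemma}
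  \label{lem:tree}
  In the recursion tree of Algorithm~\ref{alg:order}:
  \begin{enumerate}
  \item every vertex is a target of exactly one closing node;
  \item $\sum_r e(r)\leq 2m$;
  \item $\sum_r\lambda(r)=O(m\log n)$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  The first item holds because every vertex is output once. For the
  second, $e(r)$ counts ordered adjacent pairs $(x,y)$, where $x$ is
  the pivot and $y$ a target. After this node, the instance owning $y$
  has $y\in Y$ and $x\in Z$. By~\eqref{eq:first}
  and~\eqref{eq:second}, this remains so until the closing node that
  outputs $y$. Hence each ordered pair is counted at most once. For
  the third, a light child owns at most half the volume owned by its
  parent. So each vertex is owned by at most $\log_2\vol(V)$ light
  children. \qed
\end{proof}

A \emph{step} is a constant number of elementary, search tree and
forest operations, and costs $O(t_q)$. We bound the steps of each kind
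of node, excluding its recursive calls, by the quantities in
Lemma~\ref{lem:tree}. Updates of the spanning forest are counted
separately. The following data are maintained.
\begin{enumerate}
\item Every pending instance has an identifier and search trees for
  $Y$, for $X$, and for a set $\tilde Z$ with
  $Z\cap N(U)\subseteq\tilde Z\subseteq Z$. The rest of $Z$ is not
  needed, as $Z$ affects the execution only through~\eqref{eq:close}.
\item Every vertex records the identifier of its owner, if any, and
  keeps its neighbours in a search tree sorted by owner and then by
  name. One step tests adjacency, or whether a vertex has a neighbour
  with a given owner. Such neighbours can be listed in one step each.
  Changing the owner of a set $W$ takes $O(\vol(W))$ steps.
\item We keep a spanning forest of the free graph. Every free vertex
  has a \emph{counter} holding the number of its neighbours among the
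  targets of its owner. It is blue exactly when its counter is
  positive.
\end{enumerate}

When a vertex becomes a target, we \emph{promote} it: we delete it
from the free graph and increment the counters of its free neighbours
with the same owner. By Lemma~\ref{lem:free} this happens once per
vertex. Thus the initialization and all promotions take
$O(m\,t_u+m\,t_q)$ time together, and we leave them out of the next
three lemmas.

\begin{lemma}
  \label{lem:unary}
  A unary node $r$ takes $O(e(r))$ steps.
\end{lemma}
\begin{proof}
  We scan $Y$ for a non-neighbour of $x$, find none, and move $x$ from
  $X$ to $\tilde Z$. Here $e(r)=|Y|\geq 1$. \qed
\end{proof}

\begin{lemma}
  \label{lem:branching}
  A branching node $r$ takes $O(\lambda(r)+e(r))$ steps.
\end{lemma}
\begin{proof}
  The scan of $Y$ meets a non-neighbour of $x$ within $e(r)+1$ steps.
  We then alternate single steps of two procedures.

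  The first scans $Y$ and searches $G[U\setminus N(x)]$ from
  $Y\setminus N(x)$, reading the full adjacency list of each vertex
  reached. It lists $B$ and $Q$ and does not use the forest. It takes
  at least $\vol(B)$ and at most $O(\vol(B)+e(r))$ steps.

  The second lists $N(x)\cap U$ and makes its free members red. For
  each $y\in Y\cap N(x)$, it decrements the counters of the neighbours
  of $y$ in $U\setminus Y$. The flags are now as in
  Section~\ref{sub:cleanup}, and it runs the cleanup, which lists $Q$.
  After that, membership of a vertex of $U$ in $B$ can be tested in
  one step, by~\eqref{eq:basic} for targets and by
  Lemma~\ref{lem:cleanup} for the others. Finally it searches
  $G[U\setminus B]$ from $(Y\cap N(x))\cup Q$, again reading full
  adjacency lists. By (I1) for $I_2$, this lists all of
  $U\setminus B$. Since $N(x)\cap U\subseteq U\setminus B$, the
  procedure takes at least $\vol(U\setminus B)$ and at most
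  $O(\vol(U\setminus B))$ steps.

  We stop when either procedure ends, which happens within
  $O(\lambda(r)+e(r))$ steps. At that point we have lists of $Q$ and
  of one side $W\in\{B,U\setminus B\}$. By the two lower bounds,
  $\vol(W)=O(\lambda(r)+e(r))$. We undo the changes to flags and
  counters. The deletions made so far need not be undone: by
  Lemma~\ref{lem:cleanup} they concern vertices of $Q$, and so are
  part of their promotions.

  It remains to form the children in $O(\vol(W))$ steps. The set $W$
  gets a new owner identifier and new search trees. The other side
  keeps the identifier and the trees of the parent.
  \begin{itemize}
  \item Let $W=B$. Scanning $B$ and its adjacency lists gives
    $Y\cap B$, $X_B$ and $N(B)\cap(\tilde Z\cup Y)$. Together with
    $Q$, these give the three trees of $I_1$. For $I_2$, we remove
    $Y\cap B$ from $Y$, insert $Q$ into $Y$, and move $X_B\cup\{x\}$
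    from $X$ to $\tilde Z$.
  \item Let $W=U\setminus B$. By (I2), $X\setminus X_B$ consists of
    the vertices of $X\cap N(W)$ with no neighbour in $B$, so scanning
    the adjacency lists of $W$ finds it. Put
    $X_2=X\setminus(X_B\cup\{x\})$. The three trees of $I_2$ hold
    $(Y\cap W)\cup Q$, $X_2$ and
    $(N(W)\cap(\tilde Z\cup X))\setminus X_2$. For $I_1$, we move
    $Y\cap W$ from $Y$ to $\tilde Z$, remove $X\setminus X_B$ from
    $X$, and insert $Q$ into $X$.
  \end{itemize}
  Apart from the promotion of $Q$, the counters need only one
  decrement for each edge from $B\setminus Y$ to $Y\setminus B$.
  Indeed, the free vertices of $I_2$ have no neighbour in $B$. Every
  such edge has an end in $W$, so the same scan finds it. \qed
\end{proof}

\begin{lemma}
  \label{lem:closing}
  A closing node $r$ takes $O(\vol(Y)+\lambda(r)+|\tilde Z|)$ steps.
\end{lemma}
\begin{proof}
  By Lemma~\ref{lem:free}, the components of $G[U\setminus Y]$ are the
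  vertex sets of trees of the forest. By (I1), each contains a
  neighbour of $Y$. Scanning the adjacency lists of $Y$ therefore
  gives a vertex $b$ and the volume of each component, and lets us
  reset to zero all counters in $U\setminus Y$. We mark the vertices
  of $Y$ as having no owner and keep them for output.

  For each light component $D$, a graph search lists $D$. We give it a
  new identifier and collect $N(D)\cap(Y\cup\tilde Z)$, all in
  $O(\vol(D))$ steps. The heavy component keeps the old identifier.
  Its set $X$ is found by testing each vertex of $Y\cup\tilde Z$ for a
  neighbour that still has this identifier. \qed
\end{proof}

It remains to bound the terms $|\tilde Z|$. Elements enter a tree for
$\tilde Z$ only through steps counted in Lemmas~\ref{lem:unary}
and~\ref{lem:branching}. Such a tree is passed to a single child at
each pivoting and is discarded at the first closing node it reaches.
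So the sum of $|\tilde Z|$ over the closing nodes is at most
proportional to the number of steps at the other nodes. By
Lemma~\ref{lem:tree}, the total number of steps is
\[
  O\Bigl(\vol(V)+\sum_r e(r)+\sum_r\lambda(r)\Bigr)=O(m\log n).
\]
Multiplying by $t_q$ and adding the initialization and the promotions
gives $O(m\,t_u+m\,t_q\log n)$, which proves Theorem~\ref{thm:time}.

\end{document}
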